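\documentclass{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathsf{err}}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Learning Euclidean Spaces with Few Ordinal Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An ordinal constraint $(u,v,w)$ requires a mapping $f:[n]\to\R^d$ to place $u$ closer to $v$ than to $w$.
We give an algorithm that learns such a mapping from $n\cdot(d/\eps)^{O(1)}$ uniformly random constraints, in time $2^{(d/\eps)^{O(1)}}n^{O(1)}$.
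Its output violates at most an $\eps$-fraction of all constraints, provided that some mapping violates at most a $c\eps^3/d^6$-fraction, for an absolute constant $c>0$.
Nothing is assumed about the margins, the spread, or the distribution of the points.
The result extends to all constraints given by the sign of a quadratic polynomial.
In particular, it applies to the completion of matrices of low sign-rank.
\end{abstract}

\section{Introduction}
Representing objects by points in a low-dimensional Euclidean space is a basic step in data analysis.
Often the only available information about the objects is comparative: one can tell which of two objects is more similar to a third, but not by how much.
Recovering a representation from such comparisons is known as ordinal embedding, or contrastive learning.
Comparisons are expensive to collect and some of them are wrong, so one wants an algorithm that needs few of them, tolerates errors, and runs in polynomial time.

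Formally, let ${\cal T}$ be a set of ordered triples of distinct elements of $[n]$, and let $d\geq 1$.
A mapping $f:[n]\to\R^d$ satisfies the constraint $(u,v,w)\in{\cal T}$ if
\begin{align}
\|f(u)-f(v)\|_2<\|f(u)-f(w)\|_2, \label{eq:constraint}
\end{align}
and violates it otherwise.
We call the task of minimizing the fraction of violated constraints Euclidean Learning with Ordinal Constraints (ELOC).
An instance is \emph{dense} if it contains exactly one of $(u,v,w)$ and $(u,w,v)$, for all distinct $u,v,w$.

Fan et al.~\cite{FIM20} gave an approximation algorithm for dense instances with $d=1$, which takes all $\Theta(n^3)$ constraints as input.
On the other hand, for constant accuracy, $O(nd)$ random constraints contain enough information in every dimension \cite{AAE24}.
That bound is attained by minimizing the number of violated constraints in the sample, which is intractable in the worst case.
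The question is whether a sample of comparable size can be used in time polynomial in $n$.

\subsection{Our contribution}
We answer this question affirmatively for uniformly random constraints, up to a factor polynomial in $d/\eps$ in the size of the sample.

\begin{theorem}\label{thm:main}
There exist a constant $c>0$ and a randomized algorithm with the following property.
Let $d\geq1$ and $\eps\in(0,1/2)$, and suppose that a dense instance of ELOC admits a mapping into $\R^d$ that violates at most a $c\eps^3/d^6$-fraction of its constraints.
Given $n\cdot(d/\eps)^{O(1)}$ independent uniformly random constraints of the instance, the algorithm runs in time $2^{(d/\eps)^{O(1)}}n^{O(1)}$ and outputs $f:[n]\to\mathbb{Q}^d$ that, with probability at least $9/10$, violates at most an $\eps$-fraction of all constraints.
\end{theorem}

The errors in the instance may be adversarial.
Equivalently, if the optimum is at most $\eta$, then we obtain error $O(d^2\eta^{1/3})$ from $n\cdot(d/\eta)^{O(1)}$ constraints.
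For $d=1$, the algorithm of \cite{FIM20} obtains error $O(\eta^{1/8})$ from the whole instance.
As far as we know, no earlier algorithm with running time polynomial in $n$ learns an arbitrary configuration from $O(n)$ random constraints, even for fixed $d$ and $\eps$.

The proof uses only one feature of \eqref{eq:constraint}: after squaring, each term involves at most two of the points.
Fix a constant $k\geq2$; all implicit constants may depend on $k$.
A \emph{pairwise predicate of width $D$} is a polynomial
\begin{align}
\ell(x_1,\ldots,x_k)=\sum_{1\leq s<t\leq k}\phi(x_s)^\top B_{st}\,\phi(x_t),\qquad x_1,\ldots,x_k\in\R^d, \label{eq:pairwise}
\end{align}
where $D>d$, the coordinates of $\phi:\R^d\to\R^D$ are polynomials of degree at most $2$, and the first coordinate is the constant $1$.
The coefficients of $\phi$ and the entries of the matrices $B_{st}$ are integers with $D^{O(1)}$ bits.
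An \emph{instance} assigns a label $y(e)\in\{-1,1\}$ to every $k$-tuple $e$ of distinct elements of $[n]$.
Write $f(e)=(f(e_1),\ldots,f(e_k))$.
We let $\err(f)$ be the fraction of these tuples with $y(e)\ell(f(e))\leq0$, and $\OPT=\min_f\err(f)$.

\begin{theorem}\label{thm:general}
There exist a constant $c=c(k)>0$ and a randomized algorithm with the following property.
Given a pairwise predicate of width $D$, a number $\eps\in(0,1/2)$, and $n\cdot(D/\eps)^{O(1)}$ independent uniformly random labeled tuples of an instance with $\OPT\leq c\eps^3/D^6$, it runs in time $2^{(D/\eps)^{O(1)}}n^{O(1)}$ and outputs $f:[n]\to\mathbb{Q}^d$ such that $\err(f)\leq\eps$ with probability at least $9/10$.
\end{theorem}

Theorem \ref{thm:main} is the case $\ell=\|x_1-x_3\|_2^2-\|x_1-x_2\|_2^2$, with $\phi(x)=(1,x,\|x\|_2^2)$ and $D=d+2$.
The same $\phi$ handles comparisons between two arbitrary pairs, and similar/dissimilar labels defined by a distance threshold.
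Every quadratic polynomial is a pairwise predicate of width $\binom{d+2}{2}$.
Taking $x_i=(a_i,b_i)\in\R^{2r}$ and $\ell=\ip{a_1}{b_2}$, we get that an $n\times n$ matrix of sign-rank $r$ can be predicted, on all but an $\eps$-fraction of its off-diagonal entries, from $n\cdot(r/\eps)^{O(1)}$ random ones.
Both theorems also allow the sampled labels to be flipped at random at any known rate below $1/2$; see the end of Section \ref{sec:analysis}.

The exponents in our bounds are large, and we have not optimized them.
Some exponential dependence on $1/\eps$ is unavoidable in Theorem \ref{thm:general}.
Indeed, the orientation of three points in the plane is a pairwise predicate of width $3$, and some order types of $n$ points in general position need $2^{\Omega(n)}$ bits in any rational realization \cite{GPS89}.
For $\eps=n^{-3}$, the output alone then has size $2^{\Omega(\eps^{-1/3})}$.
The restriction to pairwise predicates is also natural: the predicate $x_1x_2x_3$ encodes noisy planted 3XOR, which is believed to be intractable with $O(n)$ constraints (see \cite{FPV15}).
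We leave open whether the running time can be made polynomial in $d$.

\paragraph{Brief overview of our approach.}
We first guess a set $Q\subset\R^d$ of $2^{(d/\eps)^{O(1)}}$ positions that supports a nearly optimal solution $g$.
For every point $i$ we maintain a distribution $\mu_i$ over $Q$, which we call a belief.
Whenever some bounded statistic distinguishes $g$ from a random mapping drawn from the beliefs, a multiplicative update moves the beliefs towards $g$.
This can happen only $(d/\eps)^{O(1)}$ times, so we can afford to guess the few parameters of each update.

The main step is to find such a statistic from a sparse sample, as long as the beliefs leave many labels undetermined.
We attach to each belief a feature map with only $d+2$ coordinates, which rescales space so that the belief looks well spread.
We show that every undetermined label is correlated with a sum of bilinear forms in the features of its points.
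The forms vary from tuple to tuple, but the features of a point depend only on its own belief.
Searching for the correlation is therefore a bilinear optimization problem in $O(nd)$ variables, rather than $n|Q|$.
It can be solved approximately by semidefinite programming, and $n\cdot(d/\eps)^{O(1)}$ samples suffice for its solution to generalize.

\subsection{Related work}
\paragraph{Learning from comparisons.}
Alon et al.~\cite{AAE24} determined the distribution-free sample complexity of the problem.
Efficient algorithms with provable guarantees have used additional structure.
Jain, Jamieson and Nowak \cite{JJN16} use $O(dn\log n)$ random triples, assuming that the distances are bounded and that the labels are generated by a known link function.
Ghosh, Chen and Yue \cite{GCY19} choose their queries, and assume Bradley--Terry--Luce noise.
For an arbitrary sparse set of constraints, satisfying more than a $(1/2+\eps)$-fraction is Unique-Games-hard, even if a $(1-\eps)$-fraction can be satisfied on the line \cite{ACL26}.

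\paragraph{Matrix completion and block models.}
For matrices of low sign-rank, a number of entries linear in $n$ is known to suffice when computation is unrestricted \cite{SAJ04}.
The convex methods for one-bit matrix completion assume bounded entries and random noise \cite{DPBW14}.
One could also approximate a configuration by a block model, and apply methods for sparse graphons such as \cite{ALS20}.
However, the number of blocks is then exponential in $d$, and there is evidence that efficient estimation of general block models needs a number of samples per point that grows polynomially with the number of blocks \cite{LG23}.
In contrast, our sample size is polynomial in $d$.

\paragraph{Dense instances.}
Dense constraint satisfaction problems over a finite domain admit approximation schemes \cite{AKK99}.
Dorfer et al.~\cite{DHK26} recently obtained such schemes for order types and related geometric problems, using semialgebraic regularity (see \cite{FPS16}).
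Our warm-up is a result of the same kind.
For it we claim only the running time, which is singly exponential in $(d/\eps)^{O(1)}$.

\paragraph{Techniques.}
Fooling a family of tests by multiplicative updates is the method of Trevisan, Tulsiani and Vadhan \cite{TTV09}.
Gu\'edon and Vershynin \cite{GV16} used Grothendieck's inequality for recovery from sparse random samples.
Our reweighting lemma is a variant of the outlier removal of Dunagan and Vempala \cite{DV04} and of Forster's transform \cite{For02}, and our features are coordinates in a barycentric spanner \cite{AK04}.
That a threshold function correlates with its defining polynomial is a classical observation (see \cite{GL94}).
Section \ref{sec:candidates} adapts Clarkson's random sampling \cite{Cla87}, as it is used in \cite{FPS16}.

\subsection{Organization}
Section \ref{sec:warmup} introduces beliefs and their updates, in the easier setting where the whole instance is known.
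Section \ref{sec:alg} constructs the features and describes the algorithm, which is analyzed in Section \ref{sec:analysis}.
Section \ref{sec:candidates} proves the lemma that supplies the candidate positions.

\section{Warm up: An approximation scheme when all constraints are known}\label{sec:warmup}

From now on we fix a pairwise predicate $\ell$, and we write $\sigma(x)\in\{-1,0,1\}$ for the sign of $\ell(x)$.
We assume without loss of generality that $1/\eps$ is an integer, and we write $\poly$ for $(D/\eps)^{O(1)}$.
When all labels are available, no assumption on $\OPT$ is needed.

\begin{theorem}\label{thm:dense}
Given all the labels of an instance, one can compute in time $2^{\poly}n^{O(1)}$ a mapping $f$ such that $\err(f)\leq\OPT+\eps$ with probability at least $9/10$.
\end{theorem}

The first ingredient makes the problem finite.
Its proof is deferred to Section \ref{sec:candidates}.

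\begin{lemma}[Candidate positions]\label{lem:candidates}
Given $\ell$ and a rational $\delta\in(0,1/2)$, one can compute in time $2^{(D/\delta)^{O(1)}}$ a list ${\cal L}$ of finite subsets of $\mathbb{Q}^d$ with the following property.
For every instance there exist $Q\in{\cal L}$ and $g:[n]\to Q$ with $\err(g)\leq\OPT+\delta$.
\end{lemma}

We will always have $1/\delta\leq\poly$.
Let $K\leq2^{\poly}$ be the largest size of a set in ${\cal L}$.
If $n<k^2/\delta$, then we can enumerate all mappings into all sets of ${\cal L}$ in time $2^{\poly}$.
So suppose that $n\geq k^2/\delta$.
Set $y(e)=1$ for tuples with a repeated entry, and let $\E_e$ denote the average over all $e\in[n]^k$.
At most a $\delta/2$-fraction of these tuples have a repeated entry.
Hence, for any function $G$ with values in an interval of length $b$,
\begin{align}
\left|\E_e\,G(e)-\E_{e\text{ distinct}}\,G(e)\right|\leq b\delta/2. \label{eq:distinct}
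\end{align}

\begin{definition}[Calibration]
Fix $Q\in{\cal L}$ and $g:[n]\to Q$.
A \emph{belief system} $\mu=(\mu_1,\ldots,\mu_n)$ consists of probability distributions on $Q$ with full support.
For $e\in[n]^k$, let $\mu_e=\mu_{e_1}\times\cdots\times\mu_{e_k}$.
A \emph{test} is a function $F:[n]^k\times Q^k\to[-1,1]$, and
\[
\gap(F)=\E_e\left[F(e,g(e))-\E_{x\sim\mu_e}F(e,x)\right].
\]
We say that $\mu$ is \emph{calibrated} for a set of tests if $|\gap(F)|\leq\delta$ for each of them.
\end{definition}

To \emph{round} $\mu$ is to draw $f(i)\sim\mu_i$ independently for all $i$.
If $e$ has distinct entries, then $f(e)$ has distribution $\mu_e$.

The algorithm does not know $g$, so it cannot compute gaps.
Instead, it updates the beliefs at random.
Let
\[
\gamma=1/\lceil4k/\delta\rceil,\qquad T=\lfloor2\gamma^{-2}\ln K\rfloor+1,\qquad \pi=\gamma/(8kK^k).
\]
A \emph{random move} for a set of at most four tests chooses, uniformly and independently, one of the tests $F$, a sign $\kappa\in\{-1,1\}$, a position $t\in[k]$, and elements $e_r\in[n]$ and $x_r\in Q$ for all $r\neq t$.
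For $i\in[n]$ and $q\in Q$, let $\tau_i(q)$ be the value of $\kappa F(e,x)$ at $e_t=i$ and $x_t=q$, rounded towards zero to a multiple of $\gamma/4$.
The move replaces every $\mu_i$ by
\[
\mu_i'(q)=\mu_i(q)\cdot\frac{1+\gamma\tau_i(q)}{1+\gamma\,\E_{\mu_i}\tau_i}.
\]
Because $\tau_i$ is rounded, after $T$ moves from the uniform beliefs all probabilities are rationals with $\poly$ bits.

\begin{lemma}\label{lem:calibration}
Suppose that every belief system $\mu$ is assigned a set ${\cal F}(\mu)$ of between one and four tests.
Start from the uniform beliefs, and make $T$ random moves, each for the tests assigned to the current system.
With probability at least $\pi^T$, one of the first $T$ systems $\mu$ is calibrated for ${\cal F}(\mu)$.
\end{lemma}

\begin{proof}
Define the \emph{advantage} of a move to be $\frac1n\sum_i\left(\tau_i(g(i))-\E_{\mu_i}\tau_i\right)$, and call the move \emph{good} if its advantage is at least $3\gamma/2$.
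The potential $\frac1n\sum_i\ln(1/\mu_i(g(i)))$ is non-negative, and initially at most $\ln K$.
Since $z-z^2\leq\ln(1+z)\leq z$ for $|z|\leq1/2$, a good move decreases it by at least $\gamma\cdot3\gamma/2-\gamma^2=\gamma^2/2$.
Thus the $T$ moves cannot all be good.
It therefore suffices to show that, from a system that is not calibrated, the next move is good with probability at least $\pi$.

Let $F\in{\cal F}(\mu)$ have $|\gap(F)|>\delta$.
Let $a_t$ be the expectation of $F(e,x)$ when $e$ is uniform, $x_r=g(e_r)$ for $r\leq t$, and $x_r\sim\mu_{e_r}$ independently for $r>t$.
Then $\gap(F)=a_k-a_0$, so $\kappa(a_t-a_{t-1})>\delta/k\geq4\gamma$ for some $t$ and $\kappa$.
The left side is an average, over uniform $(e_r)_{r\neq t}$ and over some distribution of $(x_r)_{r\neq t}$, of the advantage of the corresponding move before $\tau$ is rounded.
Advantages are at most $2$.
So for at least a $\gamma$-fraction of the choices of $(e_r)_{r\neq t}$, some choice of $(x_r)_{r\neq t}$ has advantage at least $2\gamma$.
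Rounding $\tau$ loses at most $\gamma/2$.
Hence the move is good with probability at least $\frac14\cdot\frac12\cdot\frac1k\cdot\gamma\cdot K^{-(k-1)}\geq\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Let $\delta=\eps/6$, and use the single test $F(e,x)=\mathbf{1}[\sigma(x)\neq y(e)]$.
One run chooses $Q\in{\cal L}$ uniformly, makes $T$ random moves from the uniform beliefs, and rounds the current system before each move.
With probability at least $\pi^T/|{\cal L}|$, it picks the set $Q$ of Lemma \ref{lem:candidates} and reaches a system that is calibrated with respect to the mapping $g$ of that lemma.
By two applications of \eqref{eq:distinct}, rounding this system gives $\E\,\err(f)\leq\err(g)+2\delta\leq\OPT+3\delta$.
By Markov's inequality for $\err(f)-\OPT$, we get $\err(f)\leq\OPT+\eps$ with probability at least $1/2$.
We perform $\lceil6|{\cal L}|\pi^{-T}\rceil\leq2^{\poly}$ runs, and return the mapping of least error.
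\end{proof}

\section{The algorithm for the general case}\label{sec:alg}

The test used above depends on the labels of all tuples, and so it cannot be evaluated from a sample.
We will replace it by four tests that can.
They are built from the features that we construct next.

\subsection{Features}

Let $\theta=\eps/(192k^3)$ and $\rho=4D^2/\theta$.
A belief may be spread over wildly different scales in different directions.
The following lemma removes this difficulty, by shrinking the vectors $\phi(q)$ on a set of small measure.

\begin{lemma}[Reweighting]\label{lem:weights}
Let $\nu$ be a rational distribution with full support on a finite set $Q\subset\mathbb{Q}^d$.
In deterministic polynomial time one can compute $w:Q\to[0,1]$ such that $\Pr_{q\sim\nu}[w(q)<1]\leq\theta$, and for all $a\in\R^D$,
\begin{align}
\max_{q\in Q}\left|\ip{a}{w(q)\phi(q)}\right|\leq\rho\cdot\E_{q\sim\nu}\left|\ip{a}{w(q)\phi(q)}\right|. \label{eq:flat}
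\end{align}
\end{lemma}

\begin{proof}
We work in phases, maintaining a set $S\subseteq Q$ that is initially $Q$.
A phase starts with $w=1$ on $S$, with $w=0$ outside $S$, and with no point marked.
Let $V$ be the span of $\phi(S)$, and let $\Sigma=\E_\nu[w^2\phi\phi^\top]$, which is positive definite on $V$.
For $q\in S$, define
\[
\lambda(q)=w(q)^2\phi(q)^\top\Sigma^{-1}\phi(q)=\max_{0\neq a\in V}\frac{\ip{a}{w(q)\phi(q)}^2}{\E_\nu\ip{a}{w\phi}^2},
\]
where the inverse is taken on $V$.
We have $\sum_{q\in S}\nu(q)\lambda(q)=\dim V\leq D$.
While some $q$ has $\lambda(q)>\rho$, we halve $w(q)$ and mark $q$.
If at some moment the vectors $\phi(q)$ of the unmarked points of $S$ no longer span $V$, we delete the marked points from $S$ and start a new phase.

Halving $w(q)$ divides $\lambda(q)$ by at most $4$, and does not decrease $\lambda$ at any other point.
So every marked point has $\lambda>\rho/4$ for the rest of its phase, and the marked points of a phase have measure at most $4D/\rho=\theta/D$.
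Each new phase has smaller $\dim V$.
It follows that there are at most $D$ phases, that $S$ never becomes empty, and that $\Pr[w<1]\leq\theta$.

During a phase, $\Sigma$ dominates the contribution of the unmarked points, which is positive definite on $V$ and has entries of polynomial bit length.
Hence $\phi(q)^\top\Sigma^{-1}\phi(q)$ is at most exponential in the input length, and each weight is halved only polynomially many times.

When the process stops, $\lambda\leq\rho$ on $S$.
If $M$ denotes the left side of \eqref{eq:flat}, then $M^2\leq\rho\,\E\ip{a}{w\phi}^2\leq\rho M\,\E|\ip{a}{w\phi}|$, which proves \eqref{eq:flat}.
\end{proof}

Given $\nu$ and these weights, define
\[
c_\nu=\E_\nu[w\phi]/\E_\nu[w],\qquad G_\nu(q)=w(q)(\phi(q)-c_\nu).
\]
Then $\E_\nu G_\nu=0$, and the first coordinate of $G_\nu$ vanishes.
Since $w(q)$ is the first coordinate of $w(q)\phi(q)$, the vector $G_\nu(q)$ is a fixed linear function of $w(q)\phi(q)$.
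So \eqref{eq:flat} also holds with $G_\nu$ in place of $w\phi$.

\begin{definition}[Features]
Among all bases of the span of $G_\nu(Q)$ that are contained in $G_\nu(Q)$, let $G_\nu(q_1),\ldots,G_\nu(q_r)$ be one of maximum volume; note that $r\leq D-1$.
Write $G_\nu(q)=\sum_j\beta_j(q)G_\nu(q_j)$.
The \emph{feature map} of $\nu$ is
\[
h_\nu(q)=(1,\beta_1(q),\ldots,\beta_r(q),0,\ldots,0)\in\R^D.
\]
\end{definition}

By Cramer's rule, $h_\nu(q)\in[-1,1]^D$.
We find the basis by exhaustive search and break ties in a fixed way, so that $h_\nu$ depends only on $\nu$.
The next lemma is the heart of the argument.
It says that if the sign of $\ell$ is uncertain under a product distribution, then it correlates with a sum of bilinear forms in the features.

\begin{lemma}[Correlation]\label{lem:correlation}
Let $\nu_1,\ldots,\nu_k$ be rational distributions with full support on $Q$, let $x\sim\nu_1\times\cdots\times\nu_k$, and let $p=\E\,\sigma(x)$.
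There exist $D\times D$ matrices $A^{st}$, with entries of absolute value at most $4\rho^2$, such that the function
\[
\psi(x)=\sum_{s<t}h_{\nu_s}(x_s)^\top A^{st}\,h_{\nu_t}(x_t)
\]
satisfies
\[
1-|p|\leq\E\left[(\sigma(x)-p)\psi(x)\right]+12k^3\theta+2\Pr[\sigma(x)=0].
\]
The matrices can be computed deterministically, in time polynomial in $|Q|^D$ and the input length.
\end{lemma}

\begin{proof}
Write $w_t$, $c_t$ and $G_t$ for the weight, center and vector that belong to $\nu_t$ and $x_t$.
Substituting $\phi(x_t)=c_t+z_t$ in \eqref{eq:pairwise} gives $\ell(x)=\sum_S\ell_S((z_t)_{t\in S})$.
Here $S$ ranges over the at most $k^2$ subsets of $[k]$ of size at most $2$, and each $\ell_S$ is linear in each of its arguments.
Define
\[
Z_S=\ell_S((G_t)_{t\in S}),\qquad Z=\sum_SZ_S,\qquad U=\E|Z|,\qquad L=\ell(x)\prod_{t=1}^kw_t=\sum_SZ_S\prod_{t\notin S}w_t.
\]
The $G_t$ are independent and have mean zero.
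Therefore $\E[Z\mid(x_t)_{t\in S}]=\sum_{S'\subseteq S}Z_{S'}$.
By inclusion--exclusion, $Z_S$ is a signed sum of at most four conditional expectations of $Z$, and so
\begin{align}
\E|Z_S|\leq4U. \label{eq:components}
\end{align}

Suppose first that $U=0$.
Then every $Z_S$ vanishes, and hence so does $L$.
Thus $\sigma(x)=0$ whenever all $w_t$ equal $1$, which has probability at least $1-k\theta\geq1/2$.
The assertion holds with $\psi=0$.

Now suppose that $U>0$, and let $\psi=Z/U$.
Applying \eqref{eq:flat} to one argument at a time, and then \eqref{eq:components}, we get $\max|Z_S|\leq\rho^2\,\E|Z_S|\leq4\rho^2U$.
When $Z_S$ is expanded in the coordinates $\beta_j$, each coefficient is a value of $\ell_S$ at basis vectors, and thus a value of $Z_S$.
So all coefficients of $\psi$ are at most $4\rho^2$ in absolute value.
Using the constant coordinate of the features for the terms with $|S|<2$, we can place these coefficients in distinct entries of the matrices $A^{st}$.

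It remains to bound the correlation.
The variable $Z_S$ is independent of $(w_t)_{t\notin S}$, and therefore
\[
\E|L-Z|\leq\sum_S\E|Z_S|\cdot\E\Big[1-\prod_{t\notin S}w_t\Big]\leq k^2\cdot4U\cdot k\theta.
\]
Since $L$ is a non-negative multiple of $\ell(x)$, we have $(\sigma-p)L=|L|-pL\geq(1-|p|)|L|$.
Using $|\sigma-p|\leq2$, we conclude that
\[
\E[(\sigma-p)Z]\geq(1-|p|)\,\E|L|-2\,\E|L-Z|\geq(1-|p|)U-3\,\E|L-Z|\geq(1-|p|-12k^3\theta)U.
\]
Dividing by $U$ finishes the proof.
\end{proof}

\subsection{The algorithm}
We search for the correlation with the following algorithmic form of Grothendieck's inequality.

\begin{theorem}[Alon \& Naor \cite{AN06}]\label{thm:AN}
There exist a rational constant $\alpha\in(0,1]$ and a deterministic polynomial-time algorithm that, given a rational matrix $C$, computes vectors $u,v$ with entries in $\{-1,1\}$ such that
\[
u^\top Cv\geq\alpha\cdot\max\{a^\top Cb:\|a\|_\infty\leq1,\ \|b\|_\infty\leq1\}.
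\]
\end{theorem}

Set
\[
R=2k^2D^2\rho^2=\Theta(D^6/\eps^2),\qquad\delta=\frac{\alpha\eps}{560R}=\Theta(\eps^3/D^6),
\]
and let $K$, $T$ and $\pi$ be as in Section \ref{sec:warmup} for this value of $\delta$.
The input is a sample of $m$ labeled tuples, where $m=n\cdot\poly$ is fixed in Lemma \ref{lem:sample}.
We write $\hE$ for the average over the sample.
The same sample is used throughout.

\begin{description}
\item{\textbf{Step 1: Guessing the candidate positions.}}
Compute the list ${\cal L}$ of Lemma \ref{lem:candidates}.
If $n<k^2/\delta$, then store all mappings of $[n]$ into a set of ${\cal L}$, and go to Step 6.
Otherwise, perform $\lceil6|{\cal L}|\pi^{-T}\rceil$ independent runs.
A run chooses $Q\in{\cal L}$ uniformly, starts from the uniform beliefs on $Q$, and repeats Steps 2--5 $T$ times.

\item{\textbf{Step 2: Rounding.}}
Round the current belief system $\mu$, and store the resulting mapping.

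\item{\textbf{Step 3: Features.}}
Let $h_i=h_{\mu_i}$ for all $i\in[n]$.
For $e\in[n]^k$, let $p_e$, $A_e^{st}$ and $\psi_e$ be given by Lemma \ref{lem:correlation} for $\mu_{e_1},\ldots,\mu_{e_k}$.
These are computed only when they are needed.

\item{\textbf{Step 4: Finding a correlation.}}
For all $s<t$, let $C^{st}$ be the $nD\times nD$ matrix such that, for all $u,v\in(\R^D)^n$,
\[
u^\top C^{st}v=\hE\left[(y(e)-p_e)\cdot u_{e_s}^\top A_e^{st}\,v_{e_t}\right].
\]
Apply Theorem \ref{thm:AN} to $C^{st}$, obtaining sign vectors $u^{st}$ and $v^{st}$.
For $e\in[n]^k$, define
\[
\chi(e)=\sum_{s<t}(u^{st}_{e_s})^\top A_e^{st}\,v^{st}_{e_t}.
\]

\item{\textbf{Step 5: Update.}}
Make a random move for the four tests
\begin{align*}
F_1(e,x)&=\sigma(x)\chi(e)/R, & F_2(e,x)&=(\sigma(x)-p_e)\psi_e(x)/(2R),\\
F_3(e,x)&=\mathbf{1}[\sigma(x)=0], & F_4(e,x)&=\sigma(x)p_e.
\end{align*}

\item{\textbf{Step 6: Selection.}}
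Among all stored mappings, output one that violates the fewest tuples of the sample.
\end{description}

Both $|\chi|$ and $|\psi_e|$ are at most $\binom k2D^2\cdot4\rho^2\leq R$, so the four tests take values in $[-1,1]$.

\section{Analysis of the algorithm}\label{sec:analysis}

We now prove Theorem \ref{thm:general}.
Choose the constant $c$ so that $c\eps^3/D^6\leq\delta$.
By Lemma \ref{lem:candidates}, we can fix $Q\in{\cal L}$ and $g:[n]\to Q$, independently of the sample, with $\err(g)\leq2\delta$.
When $n\geq k^2/\delta$, inequality \eqref{eq:distinct} gives
\begin{align}
\Pr_e[\sigma(g(e))\neq y(e)]\leq3\delta,\qquad\text{and hence}\qquad\E_e|\sigma(g(e))-y(e)|\leq6\delta. \label{eq:truth}
\end{align}

The beliefs depend on the sample, but only through $n\cdot\poly$ bits.
This is what allows us to reuse it.

\begin{lemma}\label{lem:sample}
For some $m=n\cdot\poly$, the following hold with probability at least $19/20$ over the sample.
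\begin{enumerate}
\item[(a)] For every mapping $f$ of $[n]$ into a set of ${\cal L}$, the fraction of the sample violated by $f$ is within $\delta$ of $\err(f)$.
\item[(b)] If $n\geq k^2/\delta$, then in every iteration of every possible run on $Q$, each of the two functions
\[
e\mapsto(y(e)-p_e)\chi(e)\qquad\text{and}\qquad e\mapsto(y(e)-p_e)\psi_e(g(e))
\]
has sample average within $4R\delta$ of its average over $[n]^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $|{\cal L}|K^n$ mappings in (a).
The functions in (b) are determined, with no further reference to the sample, by the sign vectors found in Step 4 and the choices made in Step 5, up to the current iteration.
In one iteration there are at most $2^{k^2nD}$ possibilities for the former, and at most $8k(nK)^k$ for the latter.
So the functions in (b) belong to a family that does not depend on the sample, and that has size at most
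\[
2T\left(2^{k^2nD}\cdot8k(nK)^k\right)^T\leq2^{n\cdot\poly}.
\]
They are bounded by $2R$ in absolute value.
By Hoeffding's inequality and a union bound, $m=\delta^{-2}n\cdot\poly$ samples suffice for (a), and for each function in the family to have sample average within $2R\delta$ of its average over distinct tuples.
By \eqref{eq:distinct}, passing to $[n]^k$ costs at most another $2R\delta$.
\end{proof}

For the next three lemmas, assume that $n\geq k^2/\delta$ and that the sample satisfies Lemma \ref{lem:sample}.
Consider an iteration of a run on $Q$ in which $\mu$ is calibrated for $F_1,\ldots,F_4$.
We first show that no correlation with the features is left.

\begin{lemma}\label{lem:no_correlation}
$\E_e\,\E_{x\sim\mu_e}\left[(\sigma(x)-p_e)\psi_e(x)\right]\leq23R\delta/\alpha$.
\end{lemma}

\begin{proof}
Since $\E_{x\sim\mu_e}\sigma(x)=p_e$, calibration for $F_1$ gives $\E_e[(\sigma(g(e))-p_e)\chi(e)]\leq R\delta$.
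By \eqref{eq:truth} and Lemma \ref{lem:sample},
\[
\sum_{s<t}(u^{st})^\top C^{st}v^{st}=\hE[(y(e)-p_e)\chi(e)]\leq R\delta+6R\delta+4R\delta=11R\delta.
\]
Let $a\in([-1,1]^D)^n$ be the vector of true features, $a_i=h_i(g(i))$.
By Theorem \ref{thm:AN},
\[
\hE[(y(e)-p_e)\psi_e(g(e))]=\sum_{s<t}a^\top C^{st}a\leq11R\delta/\alpha.
\]
Using Lemma \ref{lem:sample} and \eqref{eq:truth} once more,
\[
\E_e[(\sigma(g(e))-p_e)\psi_e(g(e))]\leq11R\delta/\alpha+4R\delta+6R\delta\leq21R\delta/\alpha.
\]
By calibration for $F_2$, replacing $g(e)$ with $x\sim\mu_e$ changes the left side by at most $2R\delta$.
\end{proof}

It follows that the beliefs determine almost all labels.

\begin{lemma}\label{lem:confident}
$\E_e[1-|p_e|]\leq31R\delta/\alpha+12k^3\theta$.
\end{lemma}

\begin{proof}
By \eqref{eq:truth}, we have $\Pr_e[\sigma(g(e))=0]\leq3\delta$.
Calibration for $F_3$ then gives $\E_e\Pr_{x\sim\mu_e}[\sigma(x)=0]\leq4\delta$.
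Averaging the inequality of Lemma \ref{lem:correlation} over $e$, and using Lemma \ref{lem:no_correlation}, we obtain the upper bound $23R\delta/\alpha+12k^3\theta+8\delta$.
The assertion follows since $R/\alpha\geq1$.
\end{proof}

Next, we show that the labels that the beliefs determine are mostly the correct ones.

\begin{lemma}\label{lem:rounding}
Rounding $\mu$ yields a mapping $f$ with $\err(f)\leq\eps/2$, with probability at least $1/2$.
\end{lemma}

\begin{proof}
Calibration for $F_4$ gives $\E_e[\sigma(g(e))p_e]\geq\E_e[p_e^2]-\delta$.
By \eqref{eq:truth}, and since $1-p_e^2\leq2(1-|p_e|)$,
\[
\E_e[1-y(e)p_e]\leq2\,\E_e[1-|p_e|]+7\delta.
\]
If $e$ has distinct entries, then $f$ violates it with probability at most $\E[1-y(e)\sigma(f(e))]=1-y(e)p_e$.
By \eqref{eq:distinct} and Lemma \ref{lem:confident},
\[
\E\,\err(f)\leq2\,\E_e[1-|p_e|]+8\delta\leq70R\delta/\alpha+24k^3\theta=\eps/8+\eps/8.
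\]
The assertion follows from Markov's inequality.
\end{proof}

The main result follows by combining these lemmas with Lemma \ref{lem:calibration}.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Fix a sample that satisfies Lemma \ref{lem:sample}.
If $n<k^2/\delta$, then $g$ itself is stored, and $\err(g)\leq2\delta\leq\eps/2$.
Otherwise, since the sample is fixed, the tests in Step 5 are determined by the current beliefs.
By Lemmas \ref{lem:calibration} and \ref{lem:rounding}, each run stores a mapping of error at most $\eps/2$ with probability at least $\pi^T/(2|{\cal L}|)$.
All runs fail with probability at most $e^{-3}<1/20$.
If such a mapping is stored, then by Lemma \ref{lem:sample}(a) the output has error at most $\eps/2+2\delta\leq\eps$.
The total probability of failure is at most $1/10$.

We turn to the running time.
There are $2^{\poly}$ runs, with $T\leq\poly$ iterations each.
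The sets of ${\cal L}$ have encoding length $2^{\poly}$, and the probabilities in the beliefs have $\poly$ bits.
So each $h_i$, $p_e$ and $A_e^{st}$ is computed in time $2^{\poly}$.
An iteration needs them for the $m$ sampled tuples, and for the $n$ tuples involved in the move.
Step 4 applies a polynomial-time algorithm to matrices of encoding length $2^{\poly}n^{O(1)}$.
The total time is therefore $2^{\poly}n^{O(1)}$.
\end{proof}

\paragraph{Random noise.}
Suppose that each sampled label is also flipped independently, with a known probability $\zeta<1/2$.
The algorithm uses the labels only in the matrices $C^{st}$, and in the violation indicator $1-(|\sigma|+y\sigma)/2$ of Step 6.
Both are affine in $y$.
We replace each observed label $y'$ by $y'/(1-2\zeta)$, which is an unbiased estimate of $y(e)$.
Lemma \ref{lem:sample} then holds with $m$ multiplied by $O((1-2\zeta)^{-2})$, and the rest of the proof is unchanged.

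\section{Bounding the number of candidate positions}\label{sec:candidates}

It remains to prove Lemma \ref{lem:candidates}.
A grid will not do, since a configuration can involve arbitrarily many scales.
Instead, we cover the points by cells that are defined by few real parameters, and on most tuples of which $\ell$ has constant sign.
We then enumerate the parameters up to combinatorial equivalence.

Let $H$ be a list of $M$ vectors in $\R^D$, to which we append the standard basis.
A \emph{generator} of $H$ is the cross product (the vector of signed maximal minors) of $D-1$ vectors from the list, taken with either sign.
A \emph{cone} of $H$ is given by $D$ generators $r^1,\ldots,r^D$, not necessarily distinct, and consists of all their linear combinations with strictly positive coefficients.
The \emph{name} of a generator or cone is the choice of indices and signs that defines it.
There are at most $(2(M+D))^{D^2}$ names of cones.
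A vector $v$ \emph{crosses} a cone if $\ip{v}{r^a}>0>\ip{v}{r^b}$ for some $a,b$.

\begin{lemma}\label{lem:cutting}
For $\beta\in(0,1/2)$ there is $M=O(D^2\beta^{-1}\ln(D/\beta))$ with the following property.
For every finitely supported distribution ${\cal P}$ on $\R^D$, there exists a list $H$ of $M$ vectors such that every non-zero $u\in\R^D$ lies in a cone of $H$ that is crossed by $v\sim{\cal P}$ with probability at most $\beta$.
\end{lemma}

\begin{proof}
Draw the $M$ vectors independently from ${\cal P}$.
Fix a name of a cone, and condition on the at most $D^2$ vectors that it uses.
If the cone is crossed with probability more than $\beta$, then the probability that none of the other vectors crosses it is at most $e^{-\beta(M-D^2)}$.
For a suitable $M$ as stated, we have $(2(M+D))^{D^2}e^{-\beta(M-D^2)}<1$.
So there exists $H$ such that every cone that is crossed by no vector of $H$ is crossed with probability at most $\beta$.

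Let $u\neq0$.
Consider the polyhedral cone of all $u'$ such that, for every $v$ in $H$ or in the standard basis, $\ip{v}{u'}$ is zero or has the same sign as $\ip{v}{u}$.
It contains no line, so it is generated by its extreme rays.
Each extreme ray is orthogonal to $D-1$ linearly independent vectors of the list, and is therefore spanned by a generator.
By Carath\'eodory's theorem, $u$ is a positive combination of at most $D$ of these generators, and by repeating one of them we get exactly $D$.
No vector of $H$ crosses the resulting cone.
\end{proof}

Multiplying each term of \eqref{eq:pairwise} by the first coordinates of the remaining vectors $\phi(x_r)$, we obtain a multilinear form $\Lambda$ on $(\R^D)^k$ with $\ell(x)=\Lambda(\phi(x_1),\ldots,\phi(x_k))$.
We say that $k$ cones \emph{certify} the sign $s\in\{-1,1\}$ if $s\Lambda\geq0$ for every choice of one of the defining generators from each cone, and $s\Lambda>0$ for at least one such choice.
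In that case, by multilinearity, $\Lambda$ has sign $s$ on the whole product of the cones.

\begin{lemma}\label{lem:homogeneous}
Let $f:[n]\to\R^d$, and let $\beta$ and $M$ be as in Lemma \ref{lem:cutting}.
There exist lists $H_1,\ldots,H_k$ of $M$ vectors, and for all $i\in[n]$ and $t\in[k]$ a cone $\Gamma_i^t$ of $H_t$ that contains $\phi(f(i))$, such that the following holds.
For all but a $kD^k\beta$-fraction of $e\in[n]^k$, either $\sigma(f(e))=0$, or the cones $\Gamma_{e_1}^1,\ldots,\Gamma_{e_k}^k$ certify $\sigma(f(e))$.
\end{lemma}

\begin{proof}
We choose the lists in order.
Suppose that the cones $\Gamma_i^s$, with generators $r_i^{s,1},\ldots,r_i^{s,D}$, are defined for all $s<t$.
For $e\in[n]^k$ and $a\in[D]^{t-1}$, let $v^t_{e,a}$ be the vector that represents the linear form
\[
u\mapsto\Lambda\left(r_{e_1}^{1,a_1},\ldots,r_{e_{t-1}}^{t-1,a_{t-1}},\,u,\,\phi(f(e_{t+1})),\ldots,\phi(f(e_k))\right).
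\]
It does not depend on $e_t$.
Apply Lemma \ref{lem:cutting} to its distribution for uniform $e$ and $a$.
Since $\phi(f(i))\neq0$, this gives $H_t$ and the cones $\Gamma_i^t$.
For all but a $kD^k\beta$-fraction of the tuples $e$, there are no $t$ and $a$ such that $v^t_{e,a}$ crosses $\Gamma_{e_t}^t$.

Fix such a tuple, with $s=\sigma(f(e))\neq0$.
We claim that if the first $t$ arguments of $\Lambda(\phi(f(e_1)),\ldots,\phi(f(e_k)))$ are replaced by generators of the corresponding cones, then $s\Lambda\geq0$ for all choices, with strict inequality for at least one.
This is clear for $t=0$.
For the inductive step, fix $a\in[D]^{t-1}$.
The number $s\ip{v^t_{e,a}}{\phi(f(e_t))}$ is non-negative, and is a positive combination of the $D$ numbers $s\ip{v^t_{e,a}}{r_{e_t}^{t,b}}$.
These do not take both signs.
Hence they are all non-negative, and one of them is positive if the combination is.
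The case $t=k$ is the assertion.
\end{proof}

To enumerate the lists we use the following standard algorithms.

\begin{theorem}[Basu, Pollack \& Roy {\cite[Theorems 13.22 and 14.16]{BPR06}}]\label{thm:BPR}
Consider $s$ polynomials of degree at most $\Delta\geq2$ in $N$ variables, with integer coefficients of at most $b$ bits.
Each of the following can be computed in time $b^{O(1)}(s\Delta)^{O(N^2)}$, and this also bounds the degrees and bit lengths in the output.
\begin{enumerate}
\item[(a)] A point realizing each realizable pattern of signs of the polynomials.
Each point is given by rational functions with integer coefficients, evaluated at a specified real root of a univariate integer polynomial.
\item[(b)] A quantifier-free formula for the projection, onto any given subset of the variables, of the set on which the polynomials have prescribed signs.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:candidates}]
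In this proof, $\poly$ stands for $(D/\delta)^{O(1)}$.
Let $\beta=\delta/(k^{k+1}D^k)$, and let $M\leq\poly$ be given by Lemma \ref{lem:cutting}.
Regard $\xi=(H_1,\ldots,H_k)$ as a point of $\R^{kMD}$.
For each $k$-tuple $\omega$ of names of cones, let the \emph{cell} $X_\omega(\xi)$ be the set of $x\in\R^d$ such that, for every $t$, the vector $\phi(x)$ lies in the cone of $H_t$ named by $\omega_t$.
There are $2^{\poly}$ such tuples $\omega$.
Call $\xi$ and $\xi'$ \emph{equivalent} if the same cells are non-empty for both, and for every $k$ names of generators, one for each list, $\Lambda$ has the same sign for both.

The condition $X_\omega(\xi)\neq\emptyset$ is the projection onto $\xi$ of a system of $O(D)$ equations and inequalities of degree at most $D$.
Its other variables are $x$ and the $kD$ coefficients of the positive combinations.
By Theorem \ref{thm:BPR}(b), this condition is determined by the signs of $2^{\poly}$ polynomials in $\xi$, of degree and bit length $2^{\poly}$.
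The values of $\Lambda$ on generators are also polynomials in $\xi$.
Applying Theorem \ref{thm:BPR}(a) to all these polynomials, we obtain in time $2^{\poly}$ a set of points $\xi'$ that meets every equivalence class.

For each such $\xi'$ and each non-empty cell $X_\omega(\xi')$, we compute a point $z_\omega$ of the cell.
This is another application of Theorem \ref{thm:BPR}(a), with one more variable for the root that describes $\xi'$.
The coordinates of $z_\omega$ are algebraic numbers of degree and logarithmic height $2^{\poly}$.
The same is true of the value of $\ell$ at any $k$ of these points, since it involves only $kd$ coordinates.
By Liouville's inequality, there is a computable $b\leq2^{\poly}$ such that all coordinates are at most $2^b$ in absolute value, and all non-zero values of $\ell$ are at least $2^{-b}$ in absolute value.
We may therefore round each $z_\omega$ to a rational point $q_\omega$ with $2^{\poly}$ bits, preserving every non-zero sign of $\ell$.
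We add the set of all points $q_\omega$ to ${\cal L}$, unless it is empty.

Finally, let $f$ be an optimal solution of some instance.
Let $\xi$ be given by Lemma \ref{lem:homogeneous}, and let $\omega(i)$ consist of the names of $\Gamma_i^1,\ldots,\Gamma_i^k$.
Let $\xi'$ be an enumerated point equivalent to $\xi$.
The cell $X_{\omega(i)}(\xi)$ contains $f(i)$, so $X_{\omega(i)}(\xi')$ is non-empty, and we can set $g(i)=q_{\omega(i)}$.
Cones with given names certify the same sign for $\xi$ and for $\xi'$.
Hence, apart from a $kD^k\beta$-fraction of $[n]^k$, we have $\sigma(g(e))=\sigma(f(e))$ whenever $\sigma(f(e))\neq0$, and in particular whenever $f$ satisfies $e$.
Tuples with distinct entries form at least a $k^{-k}$-fraction of $[n]^k$.
Thus $\err(g)\leq\err(f)+k^{k+1}D^k\beta=\OPT+\delta$.
\end{proof}

\end{document}
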